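\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{para}[theorem]{}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Andersen Filtration and the Law of Inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
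Soergel proved that Kazhdan--Lusztig polynomials count the layers of the
Andersen filtration in category $\mathcal O$. We give an elementary proof,
valid for all weights. It compares the signs of contravariant forms on the
two sides of a wall, and uses no geometry, no Soergel bimodules and no hard
Lefschetz theorem. The Kazhdan--Lusztig conjecture is not assumed.
\end{abstract}

\section{Introduction}

Andersen \cite{And} introduced a filtration on the homomorphisms from a Weyl
module to a tilting module. Soergel \cite{So} carried it over to the tilting
modules of category $\mathcal O$, which go back to Collingwood and Irving
\cite{CI}, and computed the dimensions of its layers. We show that his
theorem follows from the effect of translation functors on Verma modules,
Weyl's dimension formula and Sylvester's law of inertia.

Let $\g\supset\mathfrak b\supset\h$ be a complex semisimple Lie algebra with
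a Borel and a Cartan subalgebra. Moving all weights by $v\rho$ deforms the
Verma module $\Delta(\nu)$, its dual $\nabla(\nu)$ and the indecomposable
tilting module $K(\kappa)$ over $\C[[v]]$. A deformed map
$\Delta(\nu)\to K(\kappa)$ lies in the $i$-th step of the filtration if its
composite with every deformed map $K(\kappa)\to\nabla(\nu)$ is divisible by
$v^i$. Let $\bar F^i$ denote the layers at $v=0$. For the principal block
the theorem reads
\[
\sum_i\dim\bar F^i\Hom_\g\bigl(\Delta(-y\rho-\rho),K(-x\rho-\rho)\bigr)\,
q^{(l(x)-l(y)-i)/2}=P_{y,x}(q).
\]
The general statement, which includes singular and nonintegral weights, is
Theorem \ref{main}.

Our proof runs as follows. Over $\R[[v]]$ the pairing above is a symmetric
form, and it can be diagonalized with entries $\pm v^i$. We show that for an
indecomposable tilting module all these entries take the same value at
$v=\sqrt{-1}$. Crossing a wall produces a lattice containing the forms at
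two neighbouring weights (Proposition \ref{wall}). A count of signs (Lemma
\ref{key}) transfers the assertion from the higher weight to the lower one,
and yields the Kazhdan--Lusztig recursion along the way. We can therefore
descend from the dominant weight. Sections 2--4 fix the setting, and
Sections 5, 6 and 8 contain the argument. Section 7 is needed only for
weights that are not real.

The earlier proofs known to us rest on Hodge theory or on the theory of
weights. Soergel passes through bimodules to the equivariant intersection
cohomology of Schubert varieties. There he uses the decomposition theorem,
the fundamental example of Bernstein and Lunts \cite{BL}, and hard
Lefschetz. Williamson \cite{Wi} replaces the geometry by a local hard
Lefschetz theorem for Soergel bimodules, whose proof builds on \cite{EW}.
A third route combines K\"ubel's comparison of the Andersen and Jantzen
filtrations \cite{Ku} with the proof of the Jantzen conjectures \cite{BB}.
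Hard Lefschetz is also the tool in recent work on the analogous problem for
graded Hecke algebras \cite{Ci}.

Several of our ideas are borrowed. Carrying signs through an induction is
the method of de Cataldo and Migliorini \cite{dCM} and of Elias and
Williamson \cite{EW}. Our sign rule is an ungraded version of the local
Hodge--Riemann relations of \cite{Wi}, and the lattices in Proposition
\ref{wall} correspond to the $\mathbb P^1$-sheaves of that paper.
Contravariant forms under deformed translation were studied by Jantzen
\cite{Ja} and by Gabber and Joseph \cite{GJ}, and their signatures on
Jantzen layers by Vogan \cite{Vo} and Yee \cite{Ye1,Ye2}. The trace formula
in Lemma \ref{trace} is Bernstein's \cite{Be}. What we have not found
elsewhere is Lemma \ref{key} and the descending induction based on it. This
induction starts at the longest element, so unlike \cite{EW,Wi} it says
nothing about infinite Coxeter groups.

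\section{Deformed Verma modules}

\begin{para}
This section and the next contain standard material, compare
\cite{GJ,So} and, for the undeformed case, \cite{Hu}. We include the
arguments because we need them over $\R$.

Let $k$ be $\R$ or $\C$. For $k=\R$ the letters $\g,\mathfrak b,\h$ denote
the split real forms. Put $A=k[[v]]$ and $Q=k((v))$. Let $R\supset R^+$ be
the roots and the positive roots, $W$ the Weyl group and $Z$ the centre of
$U(\g)$. As usual $\rho$ is half the sum of $R^+$ and
$w\cdot\nu=w(\nu+\rho)-\rho$. We fix a \emph{direction} $\gamma\in\h^*$ such
that $\la\gamma,\beta^\vee\ra$ is real and nonzero for all $\beta\in R$.

By a \emph{module} we mean a $\g\otimes A$-module
$M=\bigoplus_{\nu\in\h^*}M^\nu$ such that each $M^\nu$ is free of finite
rank over $A$ and $\h$ acts on it by $\nu+v\gamma$. The deformed Verma module
$\Delta_A(\nu)$ is an example. We identify
\[
\Gamma_\nu M=\Hom(\Delta_A(\nu),M)
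\]
with the set of vectors in $M^\nu$ killed by $[\mathfrak b,\mathfrak b]$.
The Chevalley anti-involution $\tau$ makes $dM=\bigoplus\Hom_A(M^\nu,A)$ a
module, and we put $\nabla_A(\nu)=d\Delta_A(\nu)$. A \emph{$\Delta$-flag} is
a finite filtration with subquotients of the form $\Delta_A(\nu)$, and
\emph{$\nabla$-flags} are defined dually. If $E$ is a finite dimensional
representation, the tensor identity gives $E\otimes\Delta_A(\nu)$ a
$\Delta$-flag in which $\Delta_A(\nu+\kappa)$ occurs $\dim E^\kappa$ times.
\end{para}

\begin{lemma}\label{flags}
Let $M$ have a $\Delta$-flag.
\begin{enumerate}
\item $\Hom(\Delta_A(\nu),\nabla_A(\kappa))$ is $A$ for $\nu=\kappa$ and zero
otherwise.
\item If $N$ has a $\nabla$-flag, then $\Ext^1(M,N)=0$.
\item If $\nu$ is a maximal weight of $M$, then
$\Delta_A(\nu)\otimes_AM^\nu\to M$ is injective and its cokernel has a
$\Delta$-flag. Direct summands of $M$ have $\Delta$-flags.
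\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero map in (1) forces $\nu\le\kappa$, and its dual forces
$\kappa\le\nu$. This gives (1). A surjection onto $\Delta_A(\nu)$ splits if
$\nu$ is a maximal weight of its source. This remark applies to any
extension of $\Delta_A(\nu)$ by $\nabla_A(\kappa)$ or else to its dual, which
gives (2). In (3) it lets us move all subquotients $\Delta_A(\nu)$ to the
bottom of the flag. The map in (3) respects direct sums, so the last claim
follows by induction on the length of the flag.
\end{proof}

\begin{para}\label{generic}
A \emph{form} on a module $M$ is a symmetric $A$-bilinear form with
$\la Xm,n\ra=\la m,\tau(X)n\ra$ for $X\in\g$. It is \emph{perfect} if it
induces an isomorphism $M\to dM$. We give $\Delta_A(\nu)$ the Shapovalov
form, whose value on the generator is $1$. A form on $M$ restricts to each
$\Gamma_\nu M$. By Lemma \ref{flags}(1), for $\varphi\in\Gamma_\nu M$ and
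$\psi\in\Gamma_\kappa M$ we have
\begin{equation}\label{product}
\la\varphi(m),\psi(n)\ra=
\begin{cases}
\la\varphi,\psi\ra\la m,n\ra&\text{if }\nu=\kappa,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Since $\gamma$ has trivial stabilizer in $W$, the central characters
$\chi_{\nu+v\gamma}\colon Z\to Q$ are pairwise distinct. So the modules
$\Delta_A(\nu)$ become simple over $Q$, and a module $M$ with a $\Delta$-flag
becomes the direct sum of the $\Delta_A(\nu)\otimes_A\Gamma_\nu M$. Thus the
rank of $\Gamma_\nu M$ is the multiplicity of $\Delta_A(\nu)$ in the flag.
By \eqref{product}, a perfect form on $M$ restricts to a form on
$\Gamma_\nu M$ with nonzero determinant.
\end{para}

\section{Forms on tilting modules}

\begin{para}
A module is \emph{tilting} if it has a $\Delta$-flag and a $\nabla$-flag. It
is \emph{polarized} if it is also equipped with a perfect form. The
endomorphism ring of a tilting module is finite over the complete ring $A$.
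So the Krull--Schmidt theorem holds, and indecomposable tilting modules have
local endomorphism rings.

For large $n$ the Verma module $\Delta(\nu-n\rho)$ is simple, so the
Shapovalov form on $\Delta_A(\nu-n\rho)$ is perfect. Tensoring with the
simple representation of highest weight $n\rho$ gives a polarized tilting
module with highest weight $\nu$ of multiplicity one. Let $K_A(\nu)$ be an
indecomposable summand containing this weight. As its endomorphism ring is
local, an endomorphism of $K_A(\nu)$ is invertible as soon as it is so on
the weight space of $\nu$.
\end{para}

\begin{proposition}\label{tilting}
Let $K$ be tilting.
\begin{enumerate}
\item If some composite $\Delta_A(\nu)\to K\to\nabla_A(\nu)$ is a unit of
$A$, then $K_A(\nu)$ is a summand of $K$. This is the case if $\nu$ is a
maximal weight of $K$. In particular, every indecomposable tilting module is
isomorphic to some $K_A(\nu)$, and $dK_A(\nu)\cong K_A(\nu)$.
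\item If $K$ is polarized, it is an orthogonal sum of indecomposable modules.
\item $K_A(\nu)$ has a perfect form, unique up to isometry and sign.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{flags} and its dual, the two maps factor through
$\Delta_A(\nu)\hookrightarrow K_A(\nu)$ and
$K_A(\nu)\twoheadrightarrow\nabla_A(\nu)$. The resulting composite
$K_A(\nu)\to K\to K_A(\nu)$ is invertible in weight $\nu$, hence invertible.
If $\nu$ is maximal, the two maps correspond to an arbitrary vector in
$K^\nu$ and an arbitrary linear form on $K^\nu$.

(2) Take a maximal weight $\nu$ and $\varphi\in K^\nu=\Gamma_\nu K$ with
$\la\varphi,\varphi\ra$ a unit. Extend $\varphi$ to $K_A(\nu)$ and pull back
the form. The resulting map $K_A(\nu)\to dK_A(\nu)\cong K_A(\nu)$ is
invertible in weight $\nu$, so the pulled back form is perfect. Hence
$K_A(\nu)$ splits off orthogonally, and we continue with its complement.

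(3) Existence was just shown. A second perfect form is
$\la u\,\cdot,\cdot\ra$ for a selfadjoint automorphism $u$. The commutative
ring $A[u]$ is complete local with residue field $k$. By Hensel's lemma $u$
or $-u$ has a square root in it, and this root is the required isometry.
\end{proof}

\begin{para}\label{compare}
In \cite{So} the deformation of $K(\nu)\in\mathcal O$ is taken among the
summands of modules $E\otimes\Delta_A(\kappa)$ with $\Delta(\kappa)$ simple.
It is thus tilting in our sense, indecomposable and of highest weight $\nu$,
so it is our $K_A(\nu)$. For real $\nu$ the complexification of
$K_{\R[[v]]}(\nu)$ is $K_{\C[[v]]}(\nu)$. Indeed, the endomorphism ring has
residue field $\R$ and therefore stays local.
\end{para}

\section{The Andersen filtration}

\begin{definition}
For a tilting module $K$ let $F^i\subset\Gamma_\nu K$ consist of the
$\varphi$ such that $\psi\varphi\in v^iA$ for all
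$\psi\colon K\to\nabla_A(\nu)$. The images of the $F^i$ in
\[
\Gamma_\nu K/v\Gamma_\nu K=\Hom_\g(\Delta(\nu),K/vK)
\]
form the \emph{Andersen filtration}. (The left side embeds in the right side,
and the dimension of each is the multiplicity of $\nabla_A(\nu)$ in $K$.) We
write $\bar F^i$ for its layers and put
$p_\nu(K)=\sum_i\dim\bar F^i\,t^i$.
\end{definition}

\begin{para}\label{divisible}
Thus $p_\nu(K)$ counts the elementary divisors $v^i$ of the composition
pairing. If $K$ is polarized, duality identifies $\Hom(K,\nabla_A(\nu))$ with
$\Gamma_\nu K$, and the pairing becomes the form on $\Gamma_\nu K$.
Proposition \ref{tilting}(1) gives
\begin{equation}\label{triangular}
p_\nu(K_A(\nu))=1,\qquad p_\nu(K_A(\kappa))\in t\Z[t]\quad(\nu\ne\kappa).
\end{equation}
\end{para}

\begin{para}
For $\lambda\in\h^*$ let $R_\lambda$ be the system of roots $\beta$ with
$\la\lambda,\beta^\vee\ra\in\Z$, and let $R_\lambda^+=R_\lambda\cap R^+$. Its
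Weyl group $\cW$, written $W_{\bar\lambda}$ in \cite{So}, is a Coxeter group
with length function $l$, Bruhat order $\le$, longest element $w_0$ and
Kazhdan--Lusztig polynomials $P_{y,x}$. We call $\lambda$ \emph{dominant} if
$\la\lambda+\rho,\beta^\vee\ra\ge0$ for all $\beta\in R_\lambda^+$. In that
case we put
\[
\lambda_x=w_0x\cdot\lambda\qquad(x\in\cW).
\]
Let $W_\lambda\subset\cW$ be the stabilizer of $\lambda$ under the dot
action. Let $\cM_\lambda$ be the category of modules with a $\Delta$-flag
whose subquotients are among the $\Delta_A(\lambda_x)$.
\end{para}

\begin{theorem}[Soergel]\label{main}
Let $k=\C$, let $\lambda$ be dominant, and suppose that
$\la\gamma,\beta^\vee\ra>0$ for all $\beta\in R^+_\lambda$. If $x,y\in\cW$ are
longest in their cosets $xW_\lambda$ and $yW_\lambda$, then
\[
\sum_i\dim\bar F^i\Hom_\g(\Delta(\lambda_y),K(\lambda_x))\,
q^{(l(x)-l(y)-i)/2}=P_{y,x}(q).
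\]
Equivalently,
$p_{\lambda_y}(K_A(\lambda_x))=t^{l(x)-l(y)}P_{y,x}(t^{-2})$.
\end{theorem}

The case $\gamma=\rho$ is Theorem 4.4 of \cite{So}. The proof is completed in
Section 8.

\section{Counting signs}

\begin{para}
In this section $k=\R$. A \emph{lattice} is a free $A$-module $L$ of finite
rank with an $A$-valued symmetric bilinear form of nonzero determinant. We
write $\la c\ra L$ for $L$ with its form multiplied by $c$.

A lattice has an orthogonal basis, and units with positive constant term are
squares. So the form can be made diagonal with \emph{entries} $\pm v^i$. The
multiset of entries depends only on $L$, by the law of inertia. Indeed, put
$L^i=\{m\in L\mid\la m,L\ra\subset v^iA\}$. The numbers of entries $v^i$ and
$-v^i$ are the positive and negative indices of the real form on $L^i/vL^i$
induced by $v^{-i}\la\,,\ra$.

Put $\zeta=\sqrt{-1}$. We say that the entry $\pm v^i$ has \emph{order} $i$
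and \emph{phase} $\pm\zeta^i$. A lattice \emph{has phase} $\omega$ if all its
entries do. Finally, $p(L)$ denotes the sum of $t^{\mathrm{order}}$ over the
entries. For a polarized tilting module we have $p(\Gamma_\nu K)=p_\nu(K)$.
\end{para}

\begin{lemma}\label{split}
Let $L$ be a lattice and $\Lambda$ a submodule with
$vL\subset\Lambda\subset L$. Then $L$ is an orthogonal sum of sublattices $U$
such that $\Lambda$ is the sum of the $\Lambda\cap U$ and each $U$ is of one
of three kinds:
\begin{enumerate}
\item[(a)] $U$ has rank one and $\Lambda\cap U=U$;
\item[(b)] $U$ has rank one and $\Lambda\cap U=vU$;
\item[(c)] $U$ has two entries $v^i,-v^i$, and $\Lambda\cap U$ has
codimension one in $U$ and entries $v^{i+1},-v^{i+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dividing the form by a power of $v$, we may assume $\la L,L\ra=A$. By
induction it suffices to find one $U$ as listed, with unit determinant, such
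that the orthogonal projection $L\to U$ maps $\Lambda$ into $\Lambda$.

If $\la\Lambda,\Lambda\ra=A$, take $U=Am$ with $m\in\Lambda$ and $\la m,m\ra$
a unit. This is of kind (a). If $\la\Lambda,L\ra\subset vA$, take $U=Am$ with
$m\in L$ and $\la m,m\ra$ a unit. Then $\Lambda$ projects into $vU$, and $U$
is of kind (b).

In the remaining case $\la\Lambda,\Lambda\ra\subset vA$, and there are
$m\in\Lambda$ and $n\in L$ with $\la m,n\ra=1$. Take $U=Am+An$. Pairing with
$m$ shows that $\Lambda$ projects into $Am+Avn\subset\Lambda$. The Gram
matrix of $m,n$ has determinant $-1$ modulo $v$, and so has $v^{-1}$ times
the Gram matrix of $m,vn$. Hence $U$ is of kind (c).
\end{proof}

\begin{lemma}\label{key}
Let $L$ be a lattice with orthogonal sublattices $L_1,L_2$ such that $L/L_1$
is free and $L_1\oplus L_2=L_1+vL$. Suppose that
\begin{enumerate}
\item the entries of $L$ of positive order have phase $\omega$;
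\item the entries of $L_1$ have positive order;
\item the entries of $L_2$ have order at least $2$ and phase $-\omega$.
\end{enumerate}
Then $L$ and $L_1$ have phase $\omega$, and $p(L)=p(L_1)+t^{-2}p(L_2)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{split} to $\Lambda=L_1+vL$. Let $b$ and $c$ be the numbers
of summands of kinds (b) and (c). Since $L/L_1$ is free,
\[
\operatorname{rank}L_2=\operatorname{rank}L/L_1=\dim_\R L/\Lambda=b+c.
\]
Count the entries of $\Lambda$ of order at least $2$ and phase $-\omega$. By
(3) there are at least $b+c$ of them. By (1) none comes from a summand of
kind (a). None comes from a summand of kind (c) either: its entries
$v^i,-v^i$ have different phases, so (1) forces $i=0$, and it contributes
entries of order one to $\Lambda$. Hence there are at most $b$.

It follows that $c=0$ and that the entries of $L_2$ are exactly $v^2$ times
those of the summands of kind (b). These summands therefore have phase
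$\omega$. The entries of $L_1$ are the remaining entries of $\Lambda$, which
are those of the summands of kind (a). They have positive order by (2), and
so phase $\omega$ by (1). The formula for $p(L)$ follows as well.
\end{proof}

\section{Deformed translation}

\begin{para}
We keep $k=\R$. Let $\lambda$ be dominant with $W_\lambda=1$, and let $\gamma$
be as in Theorem \ref{main}. We abbreviate $\Delta_A(\lambda_x)$,
$K_A(\lambda_x)$ and $\Gamma_{\lambda_x}$ to $\Delta_x$, $K_x$ and $\Gamma_x$.

On a module with a $\Delta$-flag, $Z\otimes A$ acts through a finite
$A$-algebra, which is a product of local rings. So the module decomposes
according to central characters modulo $v$. We write $\pr_\nu$ for the
summand belonging to $\chi_\nu$. By \ref{generic} the decomposition is
orthogonal for every form.

Let $\mu$ be dominant with $\mu-\lambda$ integral, and let $E$ be the simple
representation with extremal weight $\mu-\lambda$. The functors
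\[
T=\pr_\mu(E\otimes-)\colon\cM_\lambda\to\cM_\mu,\qquad
T'=\pr_\lambda(E^*\otimes-)\colon\cM_\mu\to\cM_\lambda
\]
are exact and adjoint to each other on both sides. Give $E$ a positive
definite contravariant form and $E^*$ the dual form. Then $T$ and $T'$ take
modules with forms to modules with forms, and they preserve polarized
tilting modules. The adjunction maps
\[
\eta\colon M\to T'TM,\qquad\varepsilon\colon T'TM\to M
\]
come from the canonical maps $\R\to E^*\otimes E\to\R$. They are therefore
adjoint to each other with respect to any form on $M$.

The effect on Verma modules is read off from the weights of $E$, exactly as
in the undeformed case \cite[Chapter 2]{Ja}. We have
$T\Delta_x\cong\Delta_A(\mu_x)$, and $T'\Delta_A(\mu_x)$ has a flag with
subquotients $\Delta_u$, $u\in xW_\mu$, each occurring once. For each simple
reflection $s$ of $\cW$ we choose $\mu$ with $W_\mu=\{1,s\}$ and put
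$\theta_s=T'T$.
\end{para}

\begin{para}\label{support}
The module $\Delta_1$ is tilting, since $\Delta(\lambda_1)$ is simple. If
$x=s_1\cdots s_n$ is reduced, a flag of
$\theta_{s_n}\cdots\theta_{s_1}\Delta_1$ contains $\Delta_x$ once and
otherwise only $\Delta_u$ with $u<x$. For every dominant $\mu$ as above,
$u\le x$ implies $\mu_u\le\mu_x$. So by Proposition \ref{tilting}, $K_x$ is a
summand of this module, and $K_A(\mu_x)$ is a summand of $TK_x$.

Hence a flag of $K_A(\mu_x)$ contains only $\Delta_A(\mu_u)$ with $u\le x$,
and $\Gamma_uK_x=0$ unless $u\le x$. Moreover, for $xs>x$ the module
$\theta_sK_x$ is the sum of $K_{xs}$ and of modules $K_u$ with $u<xs$.
\end{para}

\begin{lemma}\label{out}
Given $\mu$, there are nonzero $a_y\in A$ such that adjunction is an isometry
\[
\la a_y\ra\,\Gamma_{\mu_y}N\;\cong\;\Gamma_yT'N
\]
for every polarized tilting module $N\in\cM_\mu$. If $x$ is longest in
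$xW_\mu$, then $a_x$ is a unit and $T'K_A(\mu_x)\cong K_x$.
\end{lemma}

\begin{proof}
Identify $T\Delta_y$ with $\Delta_A(\mu_y)$, and regard
$\eta\colon\Delta_y\to T'\Delta_A(\mu_y)$ as a vector $\eta_y$ in
$E^*\otimes\Delta_A(\mu_y)$. Adjunction sends $\varphi$ to
$(1\otimes\varphi)(\eta_y)$. By \eqref{product} it multiplies the form by
$a_y=\la\eta_y,\eta_y\ra$, computed with the Shapovalov form on
$\Delta_A(\mu_y)$. Taking $N=K_A(\mu_y)$ and using \ref{generic} shows
$a_y\ne0$.

Now let $x$ be longest in its coset and put $K=T'K_A(\mu_x)$. By
\ref{support}, $\lambda_x$ is the highest weight of $K$. So $K_x$ is a
summand, and $\Gamma_xK$ is a whole weight space, whence $a_x$ is a unit.
Suppose a complement of $K_x$ has a summand $K_u$. Then the form on
$\Gamma_uK$ is not divisible by $v$, so $\mu_u=\mu_x$ by \eqref{triangular}.
Thus $u\le x$ and $\Gamma_uK$ has rank one. But already
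$\Gamma_uK_x\neq0$, since Verma's embedding theorem gives
$\Delta(\lambda_u)\subset\Delta(\lambda_x)\subset K_x/vK_x$. This is a
contradiction.
\end{proof}

The next lemma is the only place where the positivity of $\gamma$ is used.

\begin{lemma}\label{trace}
Let $s$ be a simple reflection of $\cW$. Let $b_u\in A$ be the scalar by which
$\varepsilon\eta\colon\Delta_u\to\theta_s\Delta_u\to\Delta_u$ acts. There is a
sign $\sigma$, independent of $u$, such that up to a unit with positive
constant term
\[
\sigma b_u=v\quad\text{if }us>u,\qquad\sigma b_u=-v\quad\text{if }us<u.
\]
\end{lemma}

\begin{proof}
We use the trace formula of \cite{Be}. For $c\in Z$, apply the
comultiplication and take the trace of the first factor on $E$. This gives
an element $\tr_E(c)\in Z$, which acts on any $M$ as the partial trace of
the action of $c$ on $E\otimes M$. With
$D(\kappa)=\prod_{\beta\in R^+}\la\kappa+\rho,\beta^\vee\ra$ we have
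\[
D(\kappa)\,\chi_\kappa(\tr_E(c))
=\sum_\nu\dim E^\nu\;D(\kappa+\nu)\,\chi_{\kappa+\nu}(c).
\]
For sufficiently dominant integral $\kappa$ this follows from Weyl's
dimension formula, by computing the trace of $c$ on the tensor product of
$E$ with the simple module of highest weight $\kappa$. Both sides are
polynomial in $\kappa$, so the formula holds for $\kappa=\lambda_u+v\gamma$
and $c\in Z\otimes Q$.

Now $\varepsilon\eta$ is the partial trace of the projector of
$E\otimes\Delta_u$ onto $T\Delta_u\cong\Delta_A(\mu_u)$. By \ref{generic}
this projector is given by some $c\in Z\otimes Q$. Putting $w=w_0u$ we get
\[
b_u=\frac{D(\mu_u+v\gamma)}{D(\lambda_u+v\gamma)}
=\frac{D(\mu+vw^{-1}\gamma)}{D(\lambda+vw^{-1}\gamma)}.
\]
At $v=0$ the only factor that vanishes in the last quotient is the factor of
the numerator belonging to the root $\alpha\in R_\lambda^+$ of $s$. Hence
$b_u\equiv C\la\gamma,w\alpha^\vee\ra v$ modulo $v^2$, with a real constant
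$C\ne0$ independent of $u$. The root $w\alpha\in R_\lambda$ is negative
exactly when $us>u$.
\end{proof}

\begin{para}\label{normalize}
We now normalize signs. Let $y<z=ys$. By Lemma \ref{out} and Proposition
\ref{tilting}(3),
\begin{equation}\label{ratio}
\Gamma_yK\cong\la a_y/a_z\ra\,\Gamma_zK
\end{equation}
if $K=\theta_sK'$ with $K'$ polarized, and also if $K=K_x$ with $xs<x$ and
any polarization. This applies to $K_{w_0}$ for every $s$, so all
$\Gamma_yK_{w_0}$ have rank one. We make three conventions.
\begin{enumerate}
\item Fix a polarization of $K_{w_0}$. For every polarized $K$, multiply the
form on $\Gamma_yK$ by the sign of the entry of $\Gamma_yK_{w_0}$, and absorb
this sign into $a_y$. By \eqref{ratio} for $K_{w_0}$, each $a_y/a_z$ now has
positive leading coefficient.
\item Polarize each $K_x$ so that $\Gamma_xK_x$ has the entry $1$.
\item Multiply the induced form on $\theta_sK$ by $\sigma$. Since
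$\varepsilon$ was adjoint to $\eta$ and $\varepsilon\eta$ is natural, the map
$\eta\colon\Gamma_uK\to\Gamma_u\theta_sK$ now multiplies forms by
$\sigma b_u$.
\end{enumerate}
\end{para}

\begin{proposition}\label{wall}
Let $y<z=ys$ and let $K\in\cM_\lambda$ be a polarized tilting module.
\begin{enumerate}
\item The lattice $L=\Gamma_z\theta_sK$ has orthogonal sublattices
\[
L_1\cong\Gamma_yK,\qquad L_2\cong\la-v\ra\,\Gamma_zK
\]
such that $L/L_1$ is free and $L_1\oplus L_2=L_1+vL$.
\item We have $\Gamma_y\theta_sK\cong\la v\ra\,\Gamma_z\theta_sK$. If $xs<x$,
then $\Gamma_yK_x\cong\la v\ra\,\Gamma_zK_x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $T\Delta_y$ and $T\Delta_z$ with $\bar\Delta=\Delta_A(\mu_y)$ and put
$B=T'\bar\Delta$. For $u\in\{y,z\}$ we have the adjunction maps
$\eta_u\colon\Delta_u\to B$ and $\varepsilon_u\colon B\to\Delta_u$, and the
identifications
\[
\Gamma_u\theta_sK=\Hom(\bar\Delta,TK)=\Hom(B,K).
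\]
For $\varphi\in\Gamma_uK$ they match $\eta\varphi$, $T\varphi$ and
$\varphi\varepsilon_u$. We identify all these spaces with $L$ and put
$L_1=T(\Gamma_yK)$ and $L_2=T(\Gamma_zK)$. Maps from $\Delta_y$ and
$\Delta_z$ to $K$ have orthogonal images by \eqref{product}, and this remains
true after applying $T$. So $L_1$ and $L_2$ are orthogonal. Lemma \ref{out}
and \ref{normalize}(3) give
\[
L_1\cong\la\sigma b_ya_z/a_y\ra\,\Gamma_yK,\qquad
L_2\cong\la\sigma b_z\ra\,\Gamma_zK\cong\la-v\ra\,\Gamma_zK.
\]

Since $\lambda_z>\lambda_y$, there is an exact sequence
$0\to\Delta_z\to B\to\Delta_y\to0$. Neither map is divisible by $v$. By
adjunction $\Hom(\Delta_z,B)=A\eta_z$ and $\Hom(B,\Delta_y)=A\varepsilon_y$,
so we may take the maps to be $\eta_z$ and $\varepsilon_y$. By Lemma
\ref{flags}(2), applying $\Hom(-,K)$ gives an exact sequence
\[
0\to\Gamma_yK\to L\to\Gamma_zK\to0.
\]
The first map has image $L_1$. The second sends
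$\varphi\varepsilon_z\in L_2$ to $\varphi\varepsilon_z\eta_z=b_z\varphi$, so it
maps $L_2$ isomorphically onto $v\Gamma_zK$. Therefore $L/L_1$ is free and
$L_1\oplus L_2=L_1+vL$.

It remains to determine the scalar $\sigma b_ya_z/a_y$, which is independent
of $K$. For $K=K_y$ we have $L=L_1$, and this is the highest weight space of
$\theta_sK_y$. So the scalar is a unit. Its constant term is positive by Lemma
\ref{trace} and \ref{normalize}(1). This proves (1). It also shows that
$a_y/a_z$ is $v$ times the square of a unit, so (2) follows from
\eqref{ratio}.
\end{proof}

\section{Reduction to real weights}

\begin{para}
Here $k=\C$. We remove the imaginary part of $\lambda$ by two kinds of
equivalence between blocks. Equivalences of this sort are well known, compare
\cite{Fi} and \cite{CMW}. We construct them directly in order to keep track
of the direction $\gamma$.
\end{para}

\begin{lemma}\label{transport}
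Let $\Phi\colon\cM_\lambda\to\cM_{\lambda'}$ be an $A$-linear equivalence,
exact in both directions, where the target may belong to another Lie algebra
and another direction. Suppose that $\Phi\Delta_A(\nu)\cong\Delta_A(\nu')$
for a bijection $\nu\mapsto\nu'$ between the highest weights of the Verma
modules on the two sides. Then $p_\nu(K_A(\kappa))=p_{\nu'}(K_A(\kappa'))$.
\end{lemma}

\begin{proof}
Both $\Phi K_A(\kappa)$ and $K_A(\kappa')$ contain $\Delta_A(\kappa')$ with
cokernel in $\cM_{\lambda'}$, and $\Ext^1(M,-)$ vanishes on both for
$M\in\cM_{\lambda'}$. So the identity of $\Delta_A(\kappa')$ extends to maps
in both directions. Their composites fix a nonzero vector and lie in local
rings, hence are invertible. Thus $\Phi K_A(\kappa)\cong K_A(\kappa')$.

Every map from a tilting module $K$ to $\nabla_A(\nu)$ lifts to $K_A(\nu)$.
So the Andersen filtration is also defined by the composition pairing
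\[
\Gamma_\nu K\times\Hom(K,K_A(\nu))\to\Gamma_\nu K_A(\nu)\cong A,
\]
and this pairing is preserved by $\Phi$.
\end{proof}

\begin{proposition}\label{real}
It suffices to prove Theorem \ref{main} for $\lambda$ in the real span of the
roots.
\end{proposition}

\begin{proof}
Let $\xi$ be the imaginary part of $\lambda$. Suppose first that
$\la\xi,\beta^\vee\ra\ge0$ for all $\beta\in R^+$. The roots orthogonal to
$\xi$ form the root system $R'\supset R_\lambda$ of the Levi factor
$\mathfrak l$ of a standard parabolic subalgebra. For $M\in\cM_\lambda$, the
sum of the $M^\nu$ with $\nu\in\lambda+\Z R'$ is an $\mathfrak l$-module killed
by the nilradical. This functor and parabolic induction are exact, and they
exchange the deformed Verma modules of highest weight $\lambda_x$ for $\g$ and
for $\mathfrak l$. The adjunction maps are isomorphisms on Verma modules,
hence on modules with a flag. The centre of $\mathfrak l$ acts through
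$\lambda+v\gamma$, so we may restrict to $[\mathfrak l,\mathfrak l]$. There
$\lambda$ is real, while $R^+_\lambda$ and $W_\lambda$ are unchanged. Lemma
\ref{transport} settles this case.

Otherwise choose a simple root $\alpha$ of $R$ with
$\la\xi,\alpha^\vee\ra<0$, and let $r\in W$ be its reflection. Since
$\alpha\notin R_\lambda$, we have $rR^+_\lambda=R^+_{r\cdot\lambda}$. So the
pair $(r\cdot\lambda,r\gamma)$ again satisfies the hypotheses of the theorem.
Conjugation by $r$ identifies the two Coxeter groups and the two stabilizers,
and $r\cdot\lambda_x=(r\cdot\lambda)_{rxr}$. Finitely many such steps lead to
the first case. It therefore suffices to construct an equivalence as in Lemma
\ref{transport}, with $\nu'=r\cdot\nu$ and new direction $r\gamma$.

Let $e,\alpha^\vee,f$ be the $\mathfrak{sl}_2$-triple of $\alpha$, and put
$c=\la\lambda+\rho+v\gamma,\alpha^\vee\ra$. All elements of $c+\Z$ are units
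of $A$. For $M\in\cM_\lambda$ let $M_f$ be its Ore localization at $f$. The
twisted localization $f^cM_f$ of Mathieu \cite[Section 4]{Ma} consists of
symbols $f^cm$ with $m\in M_f$, and $X\in\g$ acts by
\[
Xf^cm=f^c\sum_{j\ge0}\binom{-c}{j}(\ad f)^j(X)f^{-j}m.
\]
This is an action, and twists compose additively, because the required
identities are polynomial in the exponents and hold for integers. Let
$\Phi M\subset f^cM_f$ be the submodule of vectors killed by a power of $e$.

The eigenvalues $a$ of $\alpha^\vee$ on $M$ lie in $c+\Z$. Let $M_a^e$ be the
kernel of $e$ on the $a$-eigenspace. For $m\in M^e_a$ and $b$ in $\Z$ or in
$c+\Z$ we have
\[
ef^bm=b(a+1-b)f^{b-1}m,
\]
and the coefficient is a unit unless $b=0$ or $b=a+1$. Since $e$ is locally
nilpotent on $M$, induction on the order of nilpotence gives
$M=\bigoplus_a\bigoplus_{n\ge0}f^nM^e_a$. The formula now shows that $M$ is the
$e$-nilpotent part of $M_f$, and that
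\[
\Phi M=\bigoplus_a\bigoplus_{n\ge0}f^{a+1+n}M_a^e.
\]
As $\ker e\cong M/fM$ is exact on $\cM_\lambda$, so is $\Phi$. Moreover
$(\Phi M)_f=f^cM_f$, so the same construction with $-c$ recovers $M$.

Finally let $M=\Delta_A(\nu)$, with generator $m\in M_a^e$. The vector
$f^{a+1}m$ has weight $r\cdot\nu+v\,r\gamma$. It is killed by $e$, and also by
the other simple root vectors, which commute with $f$. It generates $f^cM_f$
freely over $U(\mathfrak n^-)_f\otimes A$, where $\mathfrak n^-$ is the sum of
the negative root spaces. Hence $f^cM_f\cong\Delta_A(r\cdot\nu)_f$, and taking
$e$-nilpotent parts gives $\Phi M\cong\Delta_A(r\cdot\nu)$. So $\Phi$ lands in
$\cM_{r\cdot\lambda}$. The situation is symmetric, with $-c$ belonging to
$(r\cdot\lambda,r\gamma)$, and thus $\Phi$ is the required equivalence.
\end{proof}

\section{Proof of the main theorem}

\begin{para}
By Proposition \ref{real} and \ref{compare} we may take $k=\R$. We first
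treat a regular weight $\lambda$, with the notation and the normalizations of
Section 6. Recall that $\zeta=\sqrt{-1}$. For $y\in\cW$ consider two
statements.
\begin{itemize}
\item[$(\mathrm A_y)$] $\Gamma_yK_x$ has phase $\zeta^{l(x)-l(y)}$ for all $x$.
\item[$(\mathrm B_y)$] $\Gamma_y\theta_sK_x$ has phase $\zeta^{l(x)+1-l(y)}$ for
all $x$ and $s$ with $xs>x$.
\end{itemize}
\end{para}

\begin{lemma}\label{step}
Let $xs>x$ and $y<z=ys$, and put $\omega=\zeta^{l(x)-l(y)}$. Suppose that
$(\mathrm A_z)$ holds and that the entries of $\Gamma_z\theta_sK_x$ of positive
order have phase $\omega$. Then $\Gamma_z\theta_sK_x$ and $\Gamma_yK_x$ have
phase $\omega$, and
\begin{equation}\label{recursion}
p(\Gamma_z\theta_sK_x)=p(\Gamma_yK_x)+t^{-1}p(\Gamma_zK_x).
\end{equation}
\end{lemma}

\begin{proof}
Take $L,L_1,L_2$ from Proposition \ref{wall}(1) with $K=K_x$. If $y=x$, then
$L_2=0$ and $L=L_1$ has the single entry $1$, as required. Let $y\ne x$. We
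also have $z\ne x$, since $zs<z$. By \eqref{triangular} the entries of
$\Gamma_yK_x$ and $\Gamma_zK_x$ have positive order. So the entries of
$L_2\cong\la-v\ra\Gamma_zK_x$ have order at least $2$, and by $(\mathrm A_z)$
their phase is $-\zeta\cdot\zeta^{l(x)-l(z)}=-\omega$. Now apply Lemma
\ref{key}.
\end{proof}

\begin{proposition}\label{signs}
$(\mathrm A_y)$ and $(\mathrm B_y)$ hold for all $y\in\cW$.
\end{proposition}

\begin{proof}
We use descending induction and assume both statements for all $u>y$.

We first prove $(\mathrm A_y)$. For $y=w_0$ the lattice $\Gamma_yK_x$ is zero
unless $x=w_0$, and then its entry is $1$. For $y\ne w_0$ choose $s$ with
$z=ys>y$. If $xs<x$, the claim follows from $(\mathrm A_z)$ and Proposition
\ref{wall}(2). If $xs>x$, it follows from $(\mathrm A_z)$, $(\mathrm B_z)$ and
Lemma \ref{step}.

To prove $(\mathrm B_y)$, let $xs>x$. If $ys>y$, use $(\mathrm B_{ys})$ and
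Proposition \ref{wall}(2). Now let $ys<y$. By Proposition \ref{tilting},
$\theta_sK_x$ is an orthogonal sum of modules $K_u$, each with its form
multiplied by a sign. Only summands with $u>y$ contribute entries of positive
order to $\Gamma_y\theta_sK_x$. The sign of such a summand is an entry of
$\Gamma_u\theta_sK_x$, so it equals $\zeta^{l(x)+1-l(u)}$ by $(\mathrm B_u)$.
By $(\mathrm A_y)$, the entries that this summand contributes to
$\Gamma_y\theta_sK_x$ have phase
\[
\zeta^{l(x)+1-l(u)}\,\zeta^{l(u)-l(y)}=\zeta^{l(x)+1-l(y)}.
\]
So Lemma \ref{step} applies to the pair $ys<y$, and it gives $(\mathrm B_y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the Hecke algebra of $\cW$ over $\Z[t,t^{-1}]$, with standard basis
$H_y$ normalized as in \cite{SoKL}. The element $\underline H_s=H_s+t$ is
selfdual, and for $y<z=ys$ we have
\[
H_y\underline H_s=H_z+tH_y,\qquad H_z\underline H_s=H_y+t^{-1}H_z.
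\]
By the definition of the Kazhdan--Lusztig polynomials \cite{KL}, the only
selfdual element of $H_x+\sum_{y<x}t\Z[t]H_y$ is
\[
\underline H_x=\sum_yt^{l(x)-l(y)}P_{y,x}(t^{-2})H_y.
\]

For a tilting module $K\in\cM_\lambda$ put
$\ch K=\sum_yp_{\lambda_y}(K)H_y$. This is additive in $K$. Let $xs>x$. By
Proposition \ref{signs}, formula \eqref{recursion} holds for all $y<z=ys$. By
Proposition \ref{wall}(2) we also have
$p(\Gamma_y\theta_sK_x)=t\,p(\Gamma_z\theta_sK_x)$. Together these say that
\[
\ch(\theta_sK_x)=(\ch K_x)\,\underline H_s.
\]
Now $\ch K_1=1$, and $\theta_sK_x$ is the sum of $K_{xs}$ and of modules $K_u$
with $u<xs$. By induction on the length, every $\ch K_x$ is selfdual. It lies
in $H_x+\sum_{y<x}t\Z[t]H_y$ by \eqref{triangular} and \ref{support}. Hence
$\ch K_x=\underline H_x$, which is the theorem for $\lambda$.

Finally let $\mu$ be any real dominant weight. Then $\lambda=\mu+\rho$ is
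dominant and regular, with the same integral roots. Let $x$ and $y$ be longest
in their cosets modulo $W_\mu$. By Lemma \ref{out} we have
$T'K_A(\mu_x)\cong K_x$, and $a_y$ is a unit. Therefore
\[
p_{\mu_y}(K_A(\mu_x))=p_{\lambda_y}(K_x)=t^{l(x)-l(y)}P_{y,x}(t^{-2}).
\qedhere
\]
\end{proof}

\begin{thebibliography}{CMW13}

\bibitem[And97]{And} H.~H. Andersen, \emph{Filtrations and tilting modules},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{30} (1997), 353--366.

\bibitem[BB93]{BB} A.~Beilinson and J.~Bernstein, \emph{A proof of Jantzen
conjectures}, I.~M. Gelfand Seminar, Adv. Soviet Math. \textbf{16}, Part 1,
AMS, 1993, 1--50.

\bibitem[Ber90]{Be} J.~Bernstein, \emph{Trace in categories}, Operator
algebras, unitary representations, enveloping algebras, and invariant theory,
Progr. Math. \textbf{92}, Birkh\"auser, 1990, 417--423.

\bibitem[BL94]{BL} J.~Bernstein and V.~Lunts, \emph{Equivariant sheaves and
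functors}, Lecture Notes in Math. \textbf{1578}, Springer, 1994.

\bibitem[CI89]{CI} D.~H. Collingwood and R.~S. Irving, \emph{A decomposition
theorem for certain self-dual modules in the category $\mathcal O$}, Duke
Math. J. \textbf{58} (1989), 89--102.

\bibitem[Ciu26]{Ci} D.~Ciubotaru, \emph{Jantzen filtrations for graded affine
Hecke algebras}, arXiv:2609.03651.

\bibitem[CMW13]{CMW} S.-J. Cheng, V.~Mazorchuk and W.~Wang, \emph{Equivalence
of blocks for the general linear Lie superalgebra}, Lett. Math. Phys.
\textbf{103} (2013), 1313--1327.

\bibitem[dCM02]{dCM} M.~A. de Cataldo and L.~Migliorini, \emph{The hard
Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm.
Sup. (4) \textbf{35} (2002), 759--772.

\bibitem[EW14]{EW} B.~Elias and G.~Williamson, \emph{The Hodge theory of
Soergel bimodules}, Ann. of Math. (2) \textbf{180} (2014), 1089--1136.

\bibitem[Fie06]{Fi} P.~Fiebig, \emph{The combinatorics of category
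$\mathcal O$ over symmetrizable Kac--Moody algebras}, Transform. Groups
\textbf{11} (2006), 29--49.

\bibitem[GJ81]{GJ} O.~Gabber and A.~Joseph, \emph{Towards the Kazhdan--Lusztig
conjecture}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{14} (1981), 261--302.

\bibitem[Hum08]{Hu} J.~E. Humphreys, \emph{Representations of semisimple Lie
algebras in the BGG category $\mathcal O$}, Grad. Stud. Math. \textbf{94},
AMS, 2008.

\bibitem[Jan79]{Ja} J.~C. Jantzen, \emph{Moduln mit einem h\"ochsten Gewicht},
Lecture Notes in Math. \textbf{750}, Springer, 1979.

\bibitem[KL79]{KL} D.~Kazhdan and G.~Lusztig, \emph{Representations of Coxeter
groups and Hecke algebras}, Invent. Math. \textbf{53} (1979), 165--184.

\bibitem[K\"ub12]{Ku} J.~K\"ubel, \emph{From Jantzen to Andersen filtration via
tilting equivalence}, Math. Scand. \textbf{110} (2012), 161--180;
arXiv:1011.1794.

\bibitem[Mat00]{Ma} O.~Mathieu, \emph{Classification of irreducible weight
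modules}, Ann. Inst. Fourier \textbf{50} (2000), 537--592.

\bibitem[Soe97]{SoKL} W.~Soergel, \emph{Kazhdan--Lusztig polynomials and a
combinatoric for tilting modules}, Represent. Theory \textbf{1} (1997),
83--114.

\bibitem[Soe08]{So} W.~Soergel, \emph{Andersen filtration and hard Lefschetz},
Geom. Funct. Anal. \textbf{17} (2008), 2066--2089; arXiv:math/0604590.

\bibitem[Vog84]{Vo} D.~A. Vogan, \emph{Unitarizability of certain series of
representations}, Ann. of Math. (2) \textbf{120} (1984), 141--187.

\bibitem[Wil16]{Wi} G.~Williamson, \emph{Local Hodge theory of Soergel
bimodules}, Acta Math. \textbf{217} (2016), 341--404; arXiv:1410.2028.

\bibitem[Yee05]{Ye1} W.~L. Yee, \emph{The signature of the Shapovalov form on
irreducible Verma modules}, Represent. Theory \textbf{9} (2005), 638--677.

\bibitem[Yee12]{Ye2} W.~L. Yee, \emph{Classical and signed Kazhdan--Lusztig
polynomials: character multiplicity inversion by induction}, arXiv:1207.3423.

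\end{thebibliography}
\end{document}
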